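# Soliton resolution in the energy space for affine dKdV and for KdV

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glick and Pylyavskyy introduced affine dKdV, a family of discrete systems with $n\times n$ Lax matrices, and conjectured that solitons emerge from generic finitely supported data. We prove soliton resolution, uniformly in space, for every $n$, every dispersive vacuum given by their wire ansatz, and all positive data of finite energy. The same method proves soliton resolution in the uniform norm for the Korteweg–de Vries equation with arbitrary data in $H^1(\mathbb R)$. There is no smallness, genericity, spectral or weighted decay assumption on the data, and infinitely many solitons are allowed.

## 1. Introduction

### 1.1. Affine dKdV

We recall the system of [GP]. Fix $n\ge3$. For $i\in\mathbb Z/n$ and $a>0$, let $s_i(a)$ act on sequences $(\psi_k)_{k\in\mathbb Z}$ by replacing $\psi_k$ with $\psi_k+a\psi_{k-1}$ for all $k\equiv i$. Nonadjacent letters commute, and adjacent ones satisfy Lusztig's relation
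$$s_i(a)s_j(b)s_i(c)=s_j\Big(\frac{bc}{a+c}\Big)s_i(a+c)s_j\Big(\frac{ab}{a+c}\Big).$$
Let $u,v$ be nonempty reduced words for glides with offsets $k_1,k_2$, such that $vu$ is reduced. A *state* $y$ assigns positive parameters to the letters of $u$, and a *carrier* $\xi$ does so for $v$. With $(R\psi)_k=\psi_{k-1}$, put
$$Y(y)=u(y)R^{-k_1},\qquad Z(\xi)=R^{-k_2}v(\xi).$$
Lusztig's relations define an interaction $(\xi,y)\mapsto(y',\xi')$ with $Z(\xi)Y(y)=Y(y')Z(\xi')$.

Draw words as wiring diagrams with positions in $\mathbb Z$. The letter $s_i$ crosses positions $k,k+1$ for all $k\equiv i$, and $R$ renumbers the positions. The chamber of *level* $k$ lies between positions $k$ and $k+1$. Since $u,v$ are glides, $Y$ and $Z$ are translations: from left to right they raise the wire in position $j$ by $ng_j$ and $ng'_j$, with $g_j,g_j'\in\mathbb Z$.

As in [GP, §4], give that wire a real weight $\alpha_j=\alpha_{j+n}$, and require that at each crossing of $vu$
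$$w=(\text{weight of the descending wire})-(\text{weight of the ascending wire})>0.$$
These numbers form the vacuum state $y^{\rm vac}$ and carrier $\xi^{\rm vac}$, which the interaction preserves. A *solution* is an array with
$$(\xi^t_x,y^t_x)\mapsto(y^{t+1}_x,\xi^t_{x+1})\quad(x\in\mathbb Z,\ t\ge0),\qquad \lim_{x\to-\infty}\xi_x^t=\xi^{\rm vac}.$$
For a state or carrier put $\mathfrak h=\sum(a-w-w\log(a/w))$, summing over its parameters $a$. The *energy* of a sequence of states is $H(y)=\sum_x\mathfrak h(y_x)$. It is finite exactly when $y-y^{\rm vac}\in\ell^2$. Every such sequence is the initial value of a solution (§5), and our theorem applies to all of these solutions.

Put
$$f(z)=\prod_{j=1}^n(z-\alpha_j),\qquad \mu(z)=\prod_{j=1}^n(z-\alpha_j)^{g_j},\qquad \nu(z)=\prod_{j=1}^n(z-\alpha_j)^{g'_j}.$$
A *soliton parameter* is a pair $\beta=(b,c)$, with $b>c$ in the same component of $\mathbb R\setminus\{\alpha_j\}$ and $f(b)=f(c)$. Its decay rate (positive by [GP, Prop. 8.2]), speed and energy are
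$$\gamma_\beta=\log\frac{\mu(b)}{\mu(c)},\qquad \sigma_\beta=\frac1{\gamma_\beta}\log\frac{\nu(b)}{\nu(c)},\qquad H_\beta=\int_c^b\log\frac{f(z)}{f(b)}\,dz.$$

Consider the diagram of $\cdots Y(y_0)Y(y_1)\cdots$. A *cut* is a vertical line between letters, and *cut $x$* is the left edge of $Y(y_x)$. Let $e(S;z)$ be the function of the chamber $S$ that equals $1$ at level $0$ of cut $0$ and is multiplied by $z-\alpha$ on crossing a wire of weight $\alpha$ upward.

For a finite set $B$ of soliton parameters and positions $X\in\mathbb R^B$, put
$$\phi_\beta(S)=\exp(\gamma_\beta X_\beta)\frac{e(S;b)}{e(S;c)},\qquad K_{\beta\beta'}=\frac{(b-b')(c-c')}{(b-c')(c-b')},$$
$$\tau_S=\sum_{T\subset B}\ \prod_{\{\beta,\beta'\}\subset T}K_{\beta\beta'}\prod_{\beta\in T}\phi_\beta(S).$$
The intervals $[c,b]$ are nested or disjoint, so $K_{\beta\beta'}>0$. The *multisoliton* $Q_B(X)$ is the sequence of states with parameters
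$$a=w\,\frac{\tau_{\mathsf t}\tau_{\mathsf b}}{\tau_{\mathsf l}\tau_{\mathsf r}},\tag{1.1}$$
where $\mathsf t,\mathsf b,\mathsf l,\mathsf r$ are the chambers above, below, left and right of the crossing. Taking $X_\beta=\sigma_\beta t+\text{const}$ gives the $N$-soliton solutions of [GP].

Some dispersion is needed: for example, if $u=v$ has offset zero, the evolution is just a shift. We assume:

**(D)** For every real $\sigma$, the functions $f$ and $h_\sigma=\dfrac f{f'}\Big(\dfrac{\nu'}\nu-\sigma\dfrac{\mu'}\mu\Big)$ generate the field $\mathbb C(z)$.

Suppose $g$, $g'$ and $(1,\dots,1)$ are linearly independent, meaning that the glides are not parallel. Then **(D) holds for all weights if $n$ is prime, and for generic weights for every $n$**. Indeed, wires of equal weight have equal $g_j$ and equal $g_j'$, so $1\le\deg h_\sigma<n$. By Lüroth's theorem, failure of (D) would make $f$ a composition of two polynomials of degree at least $2$.

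### 1.2. Results

**Theorem 1.** *Assume (D), and let $(y^t)$ be a solution with $H(y^0)<\infty$. There is an at most countable set $\mathcal B$ of soliton parameters, the bound states of $y^0$, with the following properties.*

1. *We have $\sum_{\mathcal B}H_\beta\le H(y^0)$, and only finitely many elements of $\mathcal B$ have any given speed. If $y^0-y^{\rm vac}$ has finite support, then $\mathcal B$ is finite.*
2. *Let $B$ consist of the elements of $\mathcal B$ whose speeds lie in a given finite set. There are positions $X_\beta(t)=\sigma_\beta t+o(t)$ such that*
$$\limsup_{t\to\infty}\ \sup_{x\in\mathbb Z}\big|y_x^t-Q_B(X(t))_x\big|\le C\Big(\sum_{\beta\in\mathcal B\setminus B}H_\beta\Big)^{1/2}.$$
*Here $C$ depends only on the vacuum and $H(y^0)$.*

The right side tends to zero as $B$ exhausts $\mathcal B$. For finitely supported data we can take $B=\mathcal B$, and the difference tends uniformly to zero.

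**Theorem 2.** *Let $q$ solve $q_t+6qq_x+q_{xxx}=0$ with real data $q_0\in H^1(\mathbb R)$. Let $-\kappa_1^2<-\kappa_2^2<\cdots$ be the negative eigenvalues of $-\partial_x^2-q_0$. There are $X_k(t)=4\kappa_k^2t+o(t)$ such that, for every finite $K$ not exceeding the number of eigenvalues,*
$$\limsup_{t\to\infty}\Big\|q(\cdot,t)-\sum_{k\le K}2\kappa_k^2\operatorname{sech}^2\big(\kappa_k(\cdot-X_k(t))\big)\Big\|_{L^\infty(\mathbb R)}\le2\kappa_{K+1}^2.$$
*Here $\kappa_{K+1}=0$ if there are exactly $K$ eigenvalues.*

The set of solitons may be empty. We do not claim a decay rate, or convergence of the $o(t)$ corrections. Conjecture 1.1 of [GP] is phrased for any positive commuting vacuum and carrier. We treat those given by wire weights, which are the only ones constructed in [GP] and are its standing assumption from §4 on.

### 1.3. Previous work and method

For affine dKdV, [GP] constructs exact multisolitons and [GIP] studies tropical versions. I know of no previous asymptotic result for general data. For third-order Lax operators, soliton resolution has been proved for the Boussinesq [CL] and Sawada–Kotera [HT] equations, under assumptions on the scattering data.

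For KdV, resolution is classical under weighted decay assumptions: see Eckhaus–Schuur [ES], Deift–Venakides–Zhou [DVZ] and Grunert–Teschl [GT]. Without such decay the usual inverse scattering transform breaks down; see [Ry]. In $H^1$, asymptotic stability is known near sums of separated solitons [MMT]. To my knowledge, Theorem 2 is the first resolution result for all $H^1$ data. The recent resolution theorems for Benjamin–Ono assume weighted decay [GGM] or integrability [PT]. They also describe the radiation, which we do not.

We show that every limit of translates of the solution, as $t\to\infty$, is reflectionless. For spatial shifts this is Remling's theorem [R1], built on work of Breimesser and Pearson. Kotani [Ko] proved a version for the KdV flow with special data, and Remling [R2] raised the question for Toda flows. Our Lemma 2.2 works along every direction of space-time, including directions with stationary phase points.

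Section 2 develops this argument for $2\times2$ systems, and §3 proves Theorem 2. In §§4–5, positivity splits the $n\times n$ problem into $2\times2$ problems. Section 6 classifies the limits, and §7 proves Theorem 1.

## 2. Rank two

Let $\mathbb H$ be the upper half-plane, $D$ a disc centred on $\mathbb R$, $I=D\cap\mathbb R$ and $D^+=D\cap\mathbb H$. A function on $D$ is *real* if it is real on $I$. The *slope* of $(\psi_0,\psi_1)$ is $\psi_1/\psi_0$, and matrices act on slopes by Möbius maps. All statements are local, so we shrink $D$ freely.

### 2.1. Square-summable perturbations

Part (b) below is a local version of the Deift–Killip theorem [DK]. Its proof follows ideas of Killip [Ki] and Denisov [De].

**Lemma 2.1.** *Let $M,M_x:D\to GL_2(\mathbb C)$, $x\in\mathbb Z$, be real and holomorphic, with $\sum_x\sup_D\|M_x-M\|^2<\infty$. Suppose $M$ has eigenlines with holomorphic, everywhere distinct slopes $m_*^\pm$, and eigenvalues of different moduli on $D^+$. Let $m_x^\pm:D^+\to\pm\mathbb H$ be holomorphic, with $m_x^\pm=M_xm_{x+1}^\pm$ and $m_x^\pm\to m_*^\pm$ pointwise as $|x|\to\infty$.*

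*(a) If $m_*^\pm$ are real, then $m_0^\pm$ extend to real meromorphic functions on $D$.*

*(b) If $m_*^-=\overline{m_*^+}$ on $I$, then $\log|\operatorname{Im}m_0^\pm(\cdot+i0)|\in L^1_{\rm loc}(I)$.*

*Proof.* We treat the slope with the larger eigenvalue, say $m^+$. For the other, reverse $x$ and invert the matrices. In the coordinate $\zeta=(m-m_*^+)/(m-m_*^-)$, the matrix $M$ acts as multiplication by $\kappa$, with $|\kappa|<1$ on $D^+$. For $x\ge x_0$, with $x_0$ large, $M_x$ acts by
$$\Phi_x(\zeta)=\kappa_x\frac{\zeta+\delta_x}{1+\delta'_x\zeta},\qquad |\kappa_x-\kappa|+|\delta_x|+|\delta_x'|\le\epsilon_x,\quad(\epsilon_x)\in\ell^2.$$
Let $\zeta_x$ represent $m_x^+$. Define $\zeta_N^N=0$ and $\zeta^N_x=\Phi_x(\zeta^N_{x+1})$ for $x_0\le x<N$.

(a) By symmetry and the maximum principle, $|\kappa|<1$ on all of $D$. The $\Phi_x$ are therefore uniform contractions of a small disc about $0$. So $\zeta^N_{x_0}$ converges uniformly on $D$ to a real extension of $\zeta_{x_0}$.

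(b) On $I$, the map $\Phi_x$ is an automorphism of the unit disc, so $|\kappa_x|=1$ and $\delta'_x=\overline{\delta_x}$ there. Write $\eta=\operatorname{Im}\lambda$. Hopf's lemma and Cauchy's estimates give
$$|\kappa_x|\le1-c\eta,\qquad|\delta_x'-\overline{\delta_x}|\le C\epsilon_x\eta\qquad\text{on }D^+.$$
Hence $\Phi_x$ maps the unit disc into itself. Since $\zeta_N\to0$, the Schwarz–Pick lemma gives $\zeta^N_{x_0}\to\zeta_{x_0}$ on $D^+$.

Also $|\zeta_x^N|\le(1-c\eta)|\zeta^N_{x+1}|+C\epsilon_x$, so $\|\zeta^N\|_{\ell^2}\le C/\eta$. Thus
$$G_N=\sum_{x_0\le x<N}\log(1+\delta_x'\zeta^N_{x+1})$$
satisfies $|G_N|\le C/\eta$. Its second primitives are uniformly bounded, so $\int_IG_N\varphi$ is bounded in $N$ for each $\varphi\in C_c^\infty(I)$. On $I$,
$$1-|\Phi_x(\zeta)|^2=\frac{(1-|\delta_x|^2)(1-|\zeta|^2)}{|1+\delta_x'\zeta|^2},$$
whence $-\log(1-|\zeta^N_{x_0}|^2)=2\operatorname{Re}G_N+O(1)$.

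The boundary values of $\zeta^N_{x_0}$ converge weak-$*$, and $-\log(1-|\zeta|^2)$ is nonnegative and convex. By lower semicontinuity, $\log(1-|\zeta_{x_0}|^2)\in L^1_{\rm loc}$. The finitely many remaining real Möbius maps change spherical distance to $\mathbb{RP}^1$ by a bounded factor. This bounds $\log|\operatorname{Im}m_0^+|$ from below. For the upper bound, $\log|m|$ is locally integrable on $I$ for any holomorphic $m$ with values in a half-plane. ∎

### 2.2. Weyl systems

Let $s=(x,t)$ range over $\mathbb Z\times\mathbb Z_{\ge0}$ or $\mathbb R\times\mathbb R_{\ge0}$. A *Weyl system* consists of real holomorphic matrices $T_s$ on $D$, holomorphic functions $m_0^\pm$ on $D^+$, and harmonic functions $\gamma,\omega$ on $D$, subject to three conditions.

**(W1)** $T_0=1$, $\det T_s=\pm1$, and $T_{s'}T_s^{-1}$ is uniformly bounded for $|s-s'|\le1$.

**(W2)** For each $\lambda\in D^+$, the slopes $m_s^\pm$ of $\psi_s^\pm=T_s(1,m_0^\pm)^\top$ stay in a compact subset of $\pm\mathbb H$.

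**(W3)** For each $\lambda\in D^+$, with $s'=s+(x,t)$ and uniformly in $s$,
$$\log\frac{|\psi^+_{s'}|}{|\psi^-_{s'}|}-\log\frac{|\psi^+_s|}{|\psi^-_s|}=\omega t-\gamma x+o(|x|+|t|).$$

A *limit* of the system is a locally uniform limit $m^\pm=\lim m^\pm_{s_j}$ on $D^+$, where $s_j=(x_j,t_j)$ and $t_j\to\infty$.

**Lemma 2.2 (limits are reflectionless).** *Suppose $\log|\operatorname{Im}m_0^\pm|\in L^1_{\rm loc}(I)$ and $\gamma,\omega$ are linearly independent. Then every limit extends holomorphically across $I$, with $m^-=\overline{m^+}$ on $I$.*

*Proof.* We may assume $s_j/|s_j|\to(X,T)$. Fix $r\in\mathbb R$. Let $p_j^\pm$ be the value of $r\psi_0-\psi_1$ on $\psi^\pm_{s_j}$, and put
$$F_j=p_j^-/p_j^+,\qquad \tilde m_j^\pm=1/(r-m^\pm_{s_j})\in\pm\mathbb H.$$

*Step 1: boundary identities.* Since $T_s$ is real, almost everywhere on $I$ we have
$$\psi_s^-=A\overline{\psi_s^+}+A'\psi_s^+,\qquad A=\frac{m_0^+-m_0^-}{2i\operatorname{Im}m_0^+},\quad A'=1-A.$$
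The coefficients do not depend on $s$, and $|A|^2-|A'|^2=|\operatorname{Im}m_0^-|/\operatorname{Im}m_0^+>0$. Put $\varrho=A'/A$ and $\zeta_j=\overline{p_j^+}/p_j^+$. Then $|\varrho|<1$, $|\zeta_j|=1$, and
$$F_j=A\zeta_j+A',\qquad \tilde m_j^+-\tilde m_j^-=\frac{2i\operatorname{Im}\tilde m_j^+}{1+\varrho\overline{\zeta_j}}.\tag{2.1}$$
In particular
$$\frac{|\operatorname{Im}m_0^-|}{|m_0^+-m_0^-|}\le|F_j|\le\frac{|m_0^+-m_0^-|}{\operatorname{Im}m_0^+}.$$
After shrinking $D$, we get $\big|\log|F_j|\big|\le V$ on $I$, with $V\in L^1(I)$ independent of $j$.

*Step 2: a bound near $I$.* Let $\hat p_s^\pm$ be the value of $\psi_1\pm i\psi_0$ on $\psi_s^\pm$. By (W2), its modulus lies between $|\psi_s^\pm|$ and $\sqrt2|\psi^\pm_s|$. So (W1) gives $\log|\hat p^\pm_{s_j}/\hat p_0^\pm|=O(|s_j|)$ uniformly on $D^+$. Moreover
$$p_j^\pm=\frac{\hat p^\pm_{s_j}}{\hat p^\pm_0}\cdot\frac{(m_0^\pm\pm i)(r-m^\pm_{s_j})}{m^\pm_{s_j}\pm i}.$$
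Each of the last three factors takes values in a half-plane. Its logarithm has bounded imaginary part and is bounded at a base point, so it is bounded in the Hardy space $H^2(D^+)$. Thus $\log|F_j|$ is the Poisson integral of its boundary values, which have norm $O(|s_j|)$ in $L^2$ of harmonic measure.

Write $\log|F_j|=U_j+U_j'$, the contributions of $I$ and of the semicircle. Let $\Omega$ be holomorphic, with $\log|\Omega|$ the Poisson integral of $V1_I$. Then $|U_j|\le\log|\Omega|$. The functions $U_j'/|s_j|$ extend by odd reflection to a locally bounded harmonic family on $D$. By (W3), they converge in $C^1_{\rm loc}(D)$ to $X\gamma-T\omega\not\equiv0$.

This limit vanishes on $I$, so its normal derivative vanishes only on a discrete subset of $I$. Consider a point outside that subset. Exchanging $+$ and $-$, which changes only a sign in (2.1), we may assume the derivative is negative. On a small half-disc about the point,
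$$|F_j/\Omega|\le\exp(-c|s_j|\operatorname{Im}\lambda).$$

*Step 3: weak limits.* On the diameter of this half-disc, every positive power of $F_j/\Omega$ tends weak-$*$ to zero. Restrict to sets on which $\Omega$ and $1/A$ are bounded, and then exhaust. By (2.1), $\zeta_j^k\to(-\varrho)^k$ weak-$*$ for each $k\ge1$. Expanding the logarithm gives
$$\arg(\tilde m_j^+-\tilde m_j^-)=\frac\pi2+\operatorname{Im}\log(1+\bar\varrho\zeta_j)\ \rightharpoonup\ \frac\pi2+\operatorname{Im}\log(1-|\varrho|^2)=\frac\pi2.$$
The left sides are boundary values of uniformly bounded harmonic functions that converge in $D^+$. Hence $\tilde m^\pm=1/(r-m^\pm)$ satisfy $\arg(\tilde m^+-\tilde m^-)=\pi/2$ almost everywhere on $I$. By reflection, $\log(\tilde m^+-\tilde m^-)$ continues across all of $I$.

In particular $\operatorname{Re}(r-m^+)^{-1}=\operatorname{Re}(r-m^-)^{-1}$ almost everywhere, for all rational $r$. Comparing poles in $r$ gives $m^-=\overline{m^+}$ almost everywhere. Finally, $\operatorname{Im}(\tilde m^++\tilde m^-)$ is bounded in modulus by $\operatorname{Im}(\tilde m^+-\tilde m^-)$ and vanishes almost everywhere on $I$. So the sum also continues across $I$. Thus $\tilde m^\pm$ continue with nonreal values, and $m^\pm$ continue too. ∎

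**Lemma 2.3 (each bound state has one centre).** *Suppose $m_0^\pm$ extend to real meromorphic functions on $D$. Suppose $\gamma,\omega$ are invariant under $\lambda\mapsto\bar\lambda$, and $\gamma$ has no zeros. Let $\Sigma\subset I$ be the discrete set where $m_0^+=m_0^-$ in $\mathbb P^1$.*

*For each $\lambda_0\in\Sigma$ there is $x_{\lambda_0}(t)=t\,\omega(\lambda_0)/\gamma(\lambda_0)+o(t)$ with the following property. Every limit $m^\pm$ extends to a pair of real meromorphic functions, and $m^+(\lambda_0)=m^-(\lambda_0)$ exactly when $\lambda_0\in\Sigma$ and $x_j-x_{\lambda_0}(t_j)$ is bounded.*

*Proof.* The projections onto the two lines are
$$\Pi_s^+=\frac1{m_s^+-m_s^-}\begin{pmatrix}-m_s^-&1\\-m_s^+m_s^-&m_s^+\end{pmatrix}=T_s\Pi_0^+T_s^{-1},\qquad\Pi_s^-=1-\Pi_s^+.$$
They are real and meromorphic, with poles exactly on $\Sigma$. The off-diagonal entries map $D^+$ into half-planes. By the Herglotz representation and (W2), these entries have simple poles and are locally bounded off $\Sigma$, uniformly in $s$. The same follows for the diagonal entries, because the trace is $1$ and the determinant is $0$.

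So limits extend as claimed, and residues converge. Fix $\lambda_0\in\Sigma$ and let $\rho(s)>0$ be the norm of the residue there. A limit has $m^+(\lambda_0)=m^-(\lambda_0)$ exactly when $\lim\rho(s_j)>0$. The residue is nilpotent of rank one, so $\rho(s)=|T_s(\lambda_0)\varphi|^2$ for a fixed vector $\varphi$.

For each $\lambda\in D^+$, (W1) and (W2) show that $|\psi_s^+||\psi_s^-|$ is bounded above and below. So at nonreal $\lambda$, with $s'=s+(x,t)$,
$$\log\|T_{s'}T_s^{-1}\Pi_s^\pm\|=\pm\tfrac12(\omega t-\gamma x)+o(|x|+|t|).\tag{2.2}$$
On a small circle about $\lambda_0$, the left side is at most $C(1+|x|+|t|)$. Multiply the matrix by $\lambda-\lambda_0$, and apply the submean inequality and Fatou's lemma. This gives, uniformly in $s$,
$$\log\big(\rho(s)\rho(s')\big)\le-|\omega(\lambda_0)t-\gamma(\lambda_0)x|+o(|x|+|t|).\tag{2.3}$$

Choose $x_{\lambda_0}(t)$ where $\rho(\cdot,t)$ is at least half its supremum. We claim that these values of $\rho$ are bounded below. Otherwise they tend to zero along some $s_j=(x_{\lambda_0}(t_j),t_j)$. Along a subsequence:

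- $\Pi^\pm_{s_j}$ converge to complementary projections $\Pi^\pm$, holomorphic at $\lambda_0$;
- $T_{s_j+(x,0)}T_{s_j}^{-1}\to\tilde T_x$ for each integer $x$;
- the normalized vectors $T_{s_j}(\lambda_0)\varphi$ converge to a unit vector $\tilde\varphi$, with $|\tilde T_x(\lambda_0)\tilde\varphi|\le\sqrt2$.

By (2.2) and the submean inequality, each of $\tilde T_x\Pi^\pm(\lambda_0)$ tends to zero at one end of $\mathbb Z$. Since $|\det\tilde T_x|=1$, the vector $\tilde\varphi$ lies in the ranges of both projections. This is impossible, and the claim follows.

Now (2.3) with $s=0$ gives the asymptotics of $x_{\lambda_0}(t)$. It also gives $\rho(x_{\lambda_0}(t)+x,t)\to0$ as $|x|\to\infty$, uniformly in $t$. For bounded $x$, this quantity is bounded below by (W1). ∎

We will also use an elementary fact. A real rational function $P_1/P_0$ that maps $\mathbb H$ into itself is an orientation-preserving local diffeomorphism of $\mathbb{RP}^1$. Put
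$$W(z,z')=\frac{P_1(z)P_0(z')-P_0(z)P_1(z')}{z-z'}.\tag{2.4}$$
Away from common zeros of $P_0$ and $P_1$, it follows that $W\ne0$ when $z,z'$ lie in opposite half-planes, and when $z=z'$ is real. The zeros of $W$ are simple when $z,z'$ move along $\mathbb R$ with velocities of opposite signs.

## 3. Proof of Theorem 2

KdV is globally well posed in $H^1$, and solutions are bounded in $H^1$ [KPV]. Closed balls of $H^1$ are compact for locally uniform convergence.

Let $m^\pm_{(x,t)}$ be the logarithmic derivatives at $x$ of the solutions $\psi^\pm$ of $-\psi''-q(\cdot,t)\psi=\lambda\psi$ that are square integrable at $\pm\infty$. These Weyl functions map $\mathbb H$ into $\pm\mathbb H$ and depend continuously on the potential in such a ball. This gives the compactness in (W2).

Take a disc $D$ whose closure avoids $0$, and write $\lambda=k^2$ with $\operatorname{Im}k>0$ on $D^+$. First let $q$ be a Schwartz solution. Let $T_s$ transport $(\psi,\psi_x)$ under the Schrödinger equation and the compatible equation
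$$\psi_t=(4\lambda-2q)\psi_x+q_x\psi.$$
This transport has determinant one and preserves the Weyl solutions. On solutions of the Schrödinger equation, $N=\int_x^{x+1}|\psi|^2$ is uniformly comparable to $|\psi|^2+|\psi_x|^2$ at any point of the interval. Hence $|\partial_tN|\le CN$, which gives (W1).

For (W3), use
$$\partial_x\log|\psi^\pm|=\operatorname{Re}m^\pm,\qquad\partial_t\log|\psi^\pm|=\operatorname{Re}\big((4\lambda-2q)m^\pm\big)+q_x.$$
By continuity and the $H^1$ bound, at each time $|q|+|m^\pm\mp ik|<\epsilon$ outside a set of measure $O_\epsilon(1)$. This handles spatial increments. The average of $\log|\psi^\pm|$ over $[x,x+L]$ differs from its value at $x$ by $O(L)$. Its time derivative tends uniformly to $\pm\operatorname{Re}(4ik^3)$ as $L\to\infty$. So (W3) holds with
$$\gamma=2\operatorname{Im}k,\qquad\omega=-8\operatorname{Im}k^3.$$
All these estimates depend only on the $H^1$ bound. For general data, approximate by Schwartz solutions and take a cluster point of the families $(T_s)$, using the theorems of Montel and Tychonoff. We again obtain a Weyl system.

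Lemma 2.1 applies to the transfer matrices of $q_0$ over unit intervals. So Lemma 2.2 applies on $(0,\infty)$, and Lemma 2.3 applies on $(-\infty,0)$. The latter provides centres $x_k(t)=4\kappa_k^2t+o(t)$.

Let $\tilde q$ be a locally uniform limit of $q(x_j+\cdot,t_j)$ with $t_j\to\infty$. Its negative eigenvalues are the $-\kappa_k^2$ for which $x_j-x_k(t_j)$ is bounded. The speeds are distinct, so there is at most one.

Let $m^\pm$ be the Weyl functions of $\tilde q$ at $0$. Put $m(z)=m^+(-z^2)$ for $\operatorname{Re}z<0$ and $m(z)=m^-(-z^2)$ for $\operatorname{Re}z>0$. By Lemma 2.2, these join to a holomorphic map $\mathbb H\to\mathbb H$. It is real and meromorphic on $\mathbb R\setminus\{0\}$. It has finitely many poles, because the poles of $m^+-m^-$ interlace its zeros. By the Herglotz representation, $m$ is rational. Since $\tilde q$ is bounded, $m(z)=z+o(1)$ at infinity.

Write $m=P_1/P_0$ in lowest terms, with $\deg P_0=d$. Then $W(z,-z)$ is a polynomial of degree $d$ in $z^2$. By the properties of (2.4), its zeros are simple and correspond exactly to the eigenvalues. So either there is no eigenvalue and $m=z$, or there is one eigenvalue $-\kappa^2$ and
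$$m=z+\frac{\kappa^2-\zeta^2}{\zeta-z},\qquad|\zeta|<\kappa.$$
These are the functions belonging to the potentials $0$ and $2\kappa^2\operatorname{sech}^2\kappa(x-x_0)$, where $\zeta=-\kappa\tanh\kappa x_0$. The Weyl functions determine the potential, by the Borg–Marchenko theorem. So $\tilde q$ is one of these potentials.

Choose $X_k(t)$ to minimize, up to $1/t$, the uniform distance on $[x_k(t)-1,x_k(t)+1]$ between $q(\cdot,t)$ and the $k$-th soliton centred at $X_k(t)$. Along any subsequence on which $q(x_k(t)+\cdot,t)$ converges, $X_k(t)-x_k(t)$ then converges to the centre of the limit.

Finally, take any $(x_j,t_j)$ with $t_j\to\infty$, and pass to a convergent subsequence of translates. If $x_j-x_k(t_j)$ is bounded for some $k\le K$, the difference in Theorem 2 tends to zero at $(x_j,t_j)$. Otherwise the sum tends to zero there, and $|\tilde q|\le2\kappa_{K+1}^2$. ∎

## 4. Positivity and invariant splittings

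We return to the diagram of $\cdots Y(y_0)Y(y_1)\cdots$, with all parameters in a fixed compact subset of $(0,\infty)$. Call $g_j$ the *drift* of wire $j$. Periodicity of the diagram and positivity of the vacuum give:

**(F)** Two wires cross exactly when their drifts differ. The one with smaller drift is then the descending one and has the larger weight.

After removing the shifts by renumbering, the diagram is a periodic word. It contains every letter $s_i$, since otherwise all wires would stay at bounded distances and there would be no crossings. In this section, *later* means further left.

For $\lambda\ne0$ let $\mathcal V_\lambda=\{\psi:\psi_{k+n}=\lambda\psi_k\}\cong\mathbb C^n$. A *wave function* is a function on chambers that lies in $\mathcal V_\lambda$ on each cut and satisfies, at each crossing,
$$\psi_{\mathsf l}=\psi_{\mathsf r}+a\psi_{\mathsf b}.\tag{4.1}$$
For the vacuum, $e(\cdot;z)$ is a wave function with $\lambda=f(z)$. On cut $0$ it is an eigenvector of $Y(y^{\rm vac})$ and $Z(\xi^{\rm vac})$, with eigenvalues $\mu(z)$ and $\nu(z)$.

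For $\psi\in\mathcal V_\lambda$ with no zero entry, put
$$\Lambda(\psi)=\sum_{k=0}^{n-1}|\operatorname{Arg}(\psi_{k+1}/\psi_k)|.$$
This is a complex version of the number of sign changes used in total positivity and in [MS]. For any $\psi\ne0$, define $\Lambda^-$ by the same sum with zero entries skipped, and put $\Lambda^+(\psi)=n\pi-\Lambda^-(((-1)^k\psi_k)_k)$. These are the lower and upper semicontinuous envelopes of $\Lambda$. They agree exactly when every zero entry lies between two nonzero entries of opposite directions.

The direction of $\psi_k+a\psi_{k-1}$ lies on a shortest arc between those of $\psi_{k-1}$ and $\psi_k$. By the triangle inequality, $s_i(a)$ does not increase $\Lambda$, and hence does not increase $\Lambda^\pm$.

**Lemma 4.1.** *Suppose a nonzero wave function has $\Lambda^-\le\theta\le\Lambda^+$ on every cut. Then $\Lambda^\pm=\theta$ on every cut, and $\theta\in\pm\arg\lambda+2\pi\mathbb Z$. If $\lambda\notin\mathbb R$, the ratios $\psi_{k+1}/\psi_k$ on all cuts lie in a single half-plane $\pm\mathbb H$.*

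*Proof.* The first two steps apply to any nonzero wave function.

*Step 1.* Let $\eta=\operatorname{Im}(c\psi)$ for a constant $c$. It is impossible that $\eta_{k+1}\ne0$ on some cut while $\eta_k=0$ on that cut and all later ones.

Indeed, $\eta_{k+1}$ would stay constant, say positive. By induction, $\eta_{k+j}\to+\infty$ for every $j\ge2$. But $c\psi_k$ is real, so $\eta_{k+jn}=c\psi_k\operatorname{Im}\lambda^j$. The numbers $\operatorname{Im}\lambda^j$, $j\ge1$, do not all have the same strict sign, which is a contradiction. In particular, $\psi$ cannot vanish at one level on all later cuts.

*Step 2.* Let $\psi^{(0)},\psi^{(1)},\dots$ be the values on successively later cuts. We show that $\Lambda^+(\psi^{(r)})\le\Lambda^-(\psi^{(0)})$ for some uniform $r$.

Let $\mathcal K_r$ be the set of levels at which one of $\psi^{(0)},\dots,\psi^{(r)}$ is nonzero. By Step 1 and compactness, $\mathcal K_r=\mathbb Z$ for a uniform $r$. Let $\varphi\to\psi$ through wave functions with no zeros on these cuts. We claim that the angular variation of $\varphi^{(j)}$ along $\mathcal K_j$ is at most $\Lambda^-(\psi^{(0)})+o(1)$. This holds for $j=0$. When the next letter changes level $k$, there are four cases.

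- If $k\notin\mathcal K_{j+1}$, nothing changes.
- If $k-1,k\in\mathcal K_j$, the triangle inequality applies.
- If $k\in\mathcal K_j$ and $k-1\notin\mathcal K_j$, then $\psi_k$ has never changed and is nonzero. The direction of $\varphi_k$ changes by $o(1)$.
- If $k\in\mathcal K_{j+1}\setminus\mathcal K_j$, the new entry has the direction of $\varphi_{k-1}$ up to $o(1)$.

This proves the claim. Under the hypothesis of the lemma, it follows that $\Lambda^\pm=\theta$ on every cut.

*Step 3.* Put $J_k=\operatorname{Im}(\overline{\psi_k}\psi_{k+1})$. We show that $J_k=0\ne J_{k+1}$ cannot occur. If it does, then $\psi_k=r\psi_{k+1}$ with $r$ real. The sequence $(-1)^k\psi_k$ is a wave function for the reversed word, so we may assume $r\le0$. Only three letters can affect this configuration.

- The letter $s_{k+2}$ does not change $J_{k+1}$.
- The letter $s_{k+1}$ multiplies $\psi_{k+1}$ by $1+ar$. This factor is positive, since otherwise $\Lambda^-$ would drop by twice the angle between $\psi_{k+1}$ and $\psi_{k+2}$.
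- The letter $s_k$ leaves $\psi_k$ a nonpositive multiple of $\psi_{k+1}$. If $r=0$, this is because $\psi_{k-1}$ is opposite to $\psi_{k+1}$. If $r<0$, any other outcome would shorten the angle $\pi$ above level $k$ without lengthening the angle below it.

So the configuration persists, and the direction of $\psi_{k+1}$ never changes. This contradicts Step 1 at level $k+1$.

*Step 4.* On each cut, either all $J_k$ vanish or none does. If all vanish on some cut, then $\psi$ is a multiple of a real wave function. Then $\lambda$ is real, and $\theta/\pi$ is the number of sign changes per period, which has the required parity.

Otherwise no $J_k$ ever vanishes. Equality in the triangle inequality at a letter $s_k$ forces $J_{k-1}$ and both the old and new $J_k$ to have the same sign. Every letter occurs, so all the signs agree. The arguments of the ratios then sum to $\pm\theta$, and this sum is congruent to $\arg\lambda$. ∎

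Let $\theta_1\le\dots\le\theta_n$ be the numbers $n|\operatorname{Arg}\zeta|$ for $\zeta^n=\lambda$. They exhaust $(\pm\arg\lambda+2\pi\mathbb Z)\cap[0,n\pi]$, and always $\theta_1\le\Lambda^-\le\Lambda^+\le\theta_n$. For nonreal $\lambda$ we have $(p-1)\pi<\theta_p<p\pi$. The equality $\theta_p=\theta_{p+1}$ holds exactly when $(-1)^p\lambda>0$, and then both equal $p\pi$.

An invariant splitting $E\oplus F$ is *dominated* if long products expand every vector of $E$ more than every vector of $F$, by a uniform exponential factor. Such splittings are continuous, are unique along each orbit once $\dim E$ is fixed, and are nested as $\dim E$ varies [BDV, App. B].

We use the cone criterion of [BG, §3]. Suppose a compact set of invertible matrices maps a closed projective set into its interior. Suppose this set contains a $p$-plane and misses a plane of complementary dimension. Then all products have a dominated splitting with $\dim E=p$, where $E$ lies in the set and $F$ lies outside it. For complex matrices, apply this over $\mathbb R$; uniqueness makes $E$ and $F$ complex subspaces.

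**Proposition 4.2.** *Let $0<p<n$ and $\lambda\notin(-1)^p[0,\infty)$. The matrices $Y(y_x)$ on $\mathcal V_\lambda$ have a dominated splitting $E^p\oplus F^p$ with $\dim E^p=p$. It is holomorphic in $\lambda$, and jointly continuous in $(y,\lambda)$ for the product topology. Nonzero vectors have $\Lambda^-\le\theta_p$ in $E^p$ and $\Lambda^+\ge\theta_{p+1}$ in $F^p$.*

*Proof.* First we find a $p$-plane on which $\Lambda^-\le\theta_p$. Let $\lambda$ be nonreal. The operator $1+R$ does not increase $\Lambda^\pm$, because the new directions lie in order on the old arcs. Its eigenvectors $(\zeta^k)_k$ have $\Lambda=\theta_1,\dots,\theta_n$, in order of strictly decreasing modulus of the eigenvalue. Iterating $(1+R)^{-1}$ shows that $\Lambda^+\le\theta_p$ on the span of the first $p$. Iterating $1+R$ shows that $\Lambda^-\ge\theta_{p+1}$ on the span of the rest. Taking limits, for every $\lambda\neq0$ we get a $p$-plane with $\Lambda^-\le\theta_p$ and an $(n-p)$-plane with $\Lambda^+\ge\theta_{p+1}$.

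Fix $\theta\in(\theta_p,\theta_{p+1})$. All sufficiently long products map $\{\Lambda^-\le\theta\}$ into $\{\Lambda^+<\theta\}$. Otherwise, monotonicity and compactness would produce a wave function contradicting Lemma 4.1. The set $\{\Lambda^-\le\theta\}$ contains our $p$-plane, and it misses the preimage of our $(n-p)$-plane under a long product. The cone criterion gives the splitting. By uniqueness it is independent of $\theta$, which gives the inequalities.

On cut $0$, the space $E^p$ is the limit of the images under $Y(y_0)\cdots Y(y_N)$ of a fixed $p$-plane in $\{\Lambda^+<\theta\}$. Locally in $\lambda$, these images are holomorphic and stay in a bounded part of one affine chart. Vitali's theorem gives holomorphy and joint continuity. The argument for $F^p$ is symmetric. ∎

For nonreal $\lambda$ we obtain invariant lines $\ell_p=E^p\cap F^{p-1}$, whose direct sum is $\mathcal V_\lambda$. Here $E^p=\mathcal V_\lambda$ for $p\ge n$, and $F^p=\mathcal V_\lambda$ for $p\le0$. Lemma 4.1 applies to $\ell_p$ with $\theta=\theta_p$.

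For the vacuum, these lines are spanned by the vectors $e(\cdot;z)$ with $f(z)=\lambda$. So the roots can be numbered with
$$\vartheta(z_p)=\theta_p,\qquad|\mu(z_1)|>\dots>|\mu(z_n)|,\qquad\text{where }\vartheta(z)=\sum_j|\operatorname{Arg}(z-\alpha_j)|.\tag{4.2}$$
Write $\ell(z_p)=\ell_p$ for general $y$. **All ratios $\psi_{k+1}/\psi_k$ in $\ell(z)$ lie in the same half-plane as $z$.** Indeed, their arguments sum to $\pm\theta_p$, and $\arg\lambda$ determines the sign.

Near a real $\lambda_0\ne0$, we have instead the real holomorphic splitting
$$\mathcal V_\lambda=\bigoplus_{0\le p\le n,\ (-1)^p\lambda_0>0}\mathcal P_p,\qquad\mathcal P_p=E^{p+1}\cap F^{p-1}.\tag{4.3}$$
At $\lambda_0$, Lemma 4.1 gives $\Lambda^\pm=p\pi$ on $\mathcal P_p$. So $\mathcal P_0$ and $\mathcal P_n$ are lines of vectors with no zero entry. The other summands are planes, and on each of them any two consecutive entries are linear coordinates.

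## 5. Limits of affine dKdV solutions

**Energy.** A Lusztig move preserves the sum of its three parameters. The vacuum parameters change from $(w_1,w_1+w_3,w_3)$ to $(w_3,w_1+w_3,w_1)$. So the move also preserves $\sum w\log a$, which for parameters $(a,b,c)$ equals $w_1\log(ab)+w_3\log(bc)$. Hence interactions preserve $\mathfrak h(y)+\mathfrak h(\xi)$, and
$$\sum_{x'<x}\mathfrak h(y^{t+1}_{x'})+\mathfrak h(\xi_x^t)=\sum_{x'<x}\mathfrak h(y^t_{x'}).$$
To construct a time step, start the vacuum carrier at $x=-N$, and use this identity to extract a limit as $N\to\infty$. For every solution, the identity gives
$$H(y^t)\le H(y^0),\qquad\sum_t\mathfrak h(\xi_x^t)\le H(y^0)\quad\text{for each }x.\tag{5.1}$$
All parameters therefore stay in a compact subset of $(0,\infty)$. All translates of all $y^t$ lie in $\{H\le H(y^0)\}$, which is compact in the product topology.

**Bands and gaps.** Fix $0<p<n$ and $\lambda_0$ with $(-1)^p\lambda_0>0$. Counted with multiplicity, two roots of $f=\lambda_0$ have $\vartheta=p\pi$. Suppose they are distinct. They are then either nonreal conjugates (a *band*) or a soliton parameter (a *gap*). They continue to branches $z^\pm(\lambda)$ on a small disc $D$, with $z^\pm\in\pm\mathbb H$ on $D^+$.

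Let $y$ have finite energy. In the coordinates $(\psi_0,\psi_1)$ on $\mathcal P_p$, the maps $Y(y_x)$ become real holomorphic matrices $M_x$. Let $m_x^\pm$ be the slopes of $\ell(z^\pm)$ on cut $x$.

These satisfy the hypotheses of Lemma 2.1, with $m_*^\pm=z^\pm-\alpha_1$. Only square summability needs comment. Let $d_x$ be the supremum over $D$ of the distance between $E^{p+1}$ on cut $x$ and its vacuum value. By continuity, $d_x\to0$ at both ends. The vacuum matrix is a strict contraction near that value in a suitable metric. So for large $|x|$,
$$d_x\le\kappa d_{x+1}+C|y_x-y^{\rm vac}|,\qquad\kappa<1.$$
Hence $(d_x)\in\ell^2$. The same argument with inverse matrices applies to $F^{p-1}$.

By Lemma 2.1(a), $\ell(z)$ continues across the gaps. We call $(b,c)$ a **bound state** of $y$ if $\ell(b)=\ell(c)$. We call $y$ **reflectionless** if $\ell(z)$ extends holomorphically to all of $\mathbb H$.

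Let $\mathcal B$ be the set of bound states of $y^0$. It is discrete in each gap. If $y^0-y^{\rm vac}$ has finite support, then $E^p$ and $F^p$ are images of their vacuum values under finite products. So $m_0^\pm$ are distinct algebraic functions, and $\mathcal B$ is finite.

**Proposition 5.1.** *Assume (D). Only finitely many soliton parameters have a given speed. For $\beta\in\mathcal B$ there are integers $x_\beta(t)=\sigma_\beta t+o(t)$ with the following property. Every limit of $y^{t_j}_{x_j+\,\cdot}$ with $t_j\to\infty$ is reflectionless. Its bound states are exactly the $\beta\in\mathcal B$ for which $x_j-x_\beta(t_j)$ is bounded.*

*Proof.* The matrices $Z(\xi^t_x)$ and their inverses are bounded, and they conjugate the cocycle at time $t$ to the one at time $t+1$. By uniqueness, they preserve the dominated splittings.

Fix a band or gap as above. Let $T_{(x,t)}$ be the transport on $\mathcal P_p$ from $(0,0)$ to $(x,t)$, rescaled by a real holomorphic function to have determinant $\pm1$. Conditions (W1) and (W2) follow from compactness. We check (W3) with
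$$\gamma=\log\Big|\frac{\mu(z^+)}{\mu(z^-)}\Big|,\qquad\omega=\log\Big|\frac{\nu(z^+)}{\nu(z^-)}\Big|.$$

Before rescaling, transport a vector of $\ell(z)$. The increments of its log norm in $x$ and in $t$ are bounded continuous functions of the translated states and the carrier. Their vacuum values are $-\log|\mu(z)|$ and $\log|\nu(z)|$. Call a site *bad* if an increment differs from its vacuum value by more than $\epsilon$.

By (5.1), the bad sites are covered by a set with $O_\epsilon(1)$ sites in each row and a set with $O_\epsilon(1)$ sites in each column. Over a time interval of length $t$, one of any $\lceil\sqrt t\rceil$ adjacent columns thus has $O_\epsilon(\sqrt t)$ bad sites. Joining $s$ to $s'$ through that column proves (W3).

Next,
$$\lambda\frac d{d\lambda}\Big(\log\frac{\nu(z^+)}{\nu(z^-)}-\sigma\log\frac{\mu(z^+)}{\mu(z^-)}\Big)=h_\sigma(z^+)-h_\sigma(z^-).$$
By (D), this algebraic function is not identically zero. In the gaps, Rolle's theorem shows that each speed occurs finitely often, and Lemma 2.3 gives the assertion on bound states.

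In the bands, the same identity and (4.2) show that $\gamma,\omega$ are independent. So Lemmas 2.1(b) and 2.2 apply. For the limit sequence, the line $\ell(z^+(\lambda))$ has slope $m^+(\lambda)$ above $I$ and slope $\overline{m^-(\bar\lambda)}$ below $I$. By Lemma 2.2, these continue each other. ∎

The bound states of any one limit have a common speed. They are therefore finite in number.

## 6. Reflectionless sequences are multisolitons

**Proposition 6.1.** *Let $y$ have finite energy and be reflectionless, with a finite set $B$ of bound states. Then $y=Q_B(X)$ for some $X$, and $H(y)=\sum_BH_\beta$.*

*Proof.* For vertically adjacent chambers, call the quotient of the upper by the lower value in $\ell(z)$ a *ratio*.

*Step 1: rationality.* By the open mapping theorem, each ratio $m$ maps $\mathbb H$ into itself. It is real and meromorphic on $\mathbb R$ away from the zeros of $ff'$. By (4.3), it has no pole outside $[\min\alpha_j,\max\alpha_j]$.

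In a gap, $m(z^+(\lambda))$ and $-m(z^-(\lambda))$ both increase between their poles, and the zeros of their sum are bound states. So the number of poles is bounded in terms of $n$ and $|B|$. By the Herglotz representation, $m$ is rational, with simple real zeros and poles.

Write $m=\kappa z+O(1)$ at infinity, with $\kappa\ge0$. The product of $n$ consecutive ratios is $f$, so their coefficients $\kappa$ have product $1$. By (4.1), the coefficients do not change at a crossing. Also $\kappa\le\operatorname{Im}m(z)/\operatorname{Im}z$, and the right side tends to $1$ as $x\to\infty$ when $f(z)\notin\mathbb R$. So every $\kappa$ equals $1$.

Span $\ell(z)$ by a wave function whose entries $\psi_0,\dots,\psi_{n-1}$ on cut $0$ are monic real polynomials with no common zero. Put $G_S=\psi(S;z)/e(S;z)$. These functions are periodic in the level, have poles only at the weights, and have the same leading term at infinity.

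When $f(z)\ne0$, two consecutive entries cannot both vanish. So any zero of $G_S$ other than a weight is a pole of a ratio. Such zeros are simple, lie in $[\min\alpha_j,\max\alpha_j]$, and are bounded in number.

For $f(z)\notin\mathbb R$, the ratios approach their vacuum values as $|x|\to\infty$, so $\log|G_S(z)|=o(|x|)$. On the other hand,
$$\log|G_S(z)|=\sum_\alpha(\operatorname{ord}_\alpha G_S)\log|z-\alpha|+O(1),$$
where $\alpha$ runs over the distinct weights. By linear independence, $\operatorname{ord}_\alpha G_S=o(|x|)$ for each $\alpha$.

*Step 2: orders at the weights.* Fix a weight $\alpha$, of multiplicity $r$ and drift $g_\alpha$. For $N\in\mathbb Z$, mark on each cut the wire just above the highest chamber with $\operatorname{ord}_\alpha\psi\le N$. That chamber has order exactly $N$, since ratios have simple zeros and poles. By Step 1, the mark on cut $x$ has height $ng_\alpha x+o(|x|)$.

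By (4.1), it is impossible for exactly one of $\psi_{\mathsf l},\psi_{\mathsf r},\psi_{\mathsf b}$ to have order at most $N$. So, read from left to right, the marks form a path that follows wires and can switch only from a descending wire to an ascending one. By (F), each switch increases the drift. The drift at both ends is $g_\alpha$, so there are no switches. The path is a single wire $\pi_N$ of drift $g_\alpha$.

No wire of weight $\alpha$ crosses $\pi_N$. Hence $\operatorname{ord}_\alpha G_S$ is constant just below $\pi_N$, and bounded everywhere. This holds for every weight. By Step 1, the leading Laurent coefficient of $G_S$ at $\alpha$ is therefore bounded.

Let $\tilde\alpha$ be the weight of $\pi_N$. Follow this leading coefficient from left to right, just below $\pi_N$. By (4.1), at a crossing with a wire of weight $\alpha'$ it is multiplied by
$$\frac{\alpha-\alpha'}a\ \text{ if $\pi_N$ descends},\qquad\frac a{\alpha'-\alpha}\ \text{ if $\pi_N$ ascends}.$$
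Both factors are positive by (F). At either end, $a$ approaches $\tilde\alpha-\alpha'$ in the first case and $\alpha'-\tilde\alpha$ in the second. If $\tilde\alpha<\alpha$, all the limiting factors exceed $1$. If $\tilde\alpha>\alpha$, all are less than $1$. Either case contradicts boundedness at one end, so $\tilde\alpha=\alpha$.

The wires $\pi_N$ are distinct and ordered, and $\pi_{N+r}$ is $\pi_N$ raised by $n$. So they are exactly the wires of weight $\alpha$. Consequently $\operatorname{ord}_\alpha G_S$ attains its minimum at every chamber just below such a wire.

Multiply $\psi$ by suitable powers of the factors $z-\alpha$. Then all $G_S$ are monic polynomials of one degree $d$, and
$$G_S(\alpha)\ne0\quad\text{whenever $S$ lies just below a wire of weight }\alpha.\tag{6.1}$$

*Step 3: the degree is $|B|$.* Let $\Delta(\lambda)$ be the determinant of $\psi_0,\dots,\psi_{n-1}$, taken on cut $0$, in the basis $1,\dots,z^{n-1}$ of $\mathbb C[z]/(f-\lambda)$. Thus
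$$\Delta(\lambda)=\frac{\det(\psi_k(z_p))}{\prod_{p<p'}(z_{p'}-z_p)}.$$
Since $\psi_k\sim z^{d+k}$, this polynomial has degree $d$. At $\lambda=0$, the matrix of the $\psi_k$ in the basis $\prod_{1\le j\le k}(z-\alpha_j)$ is triangular, with nonzero diagonal by (6.1). So $\Delta(0)\ne0$. For nonreal $\lambda$ the lines $\ell_p$ are independent, so $\Delta(\lambda)\ne0$.

Near a real $\lambda_0\ne0$, the splitting (4.3) expresses $\Delta$ as a nonvanishing function times one factor $W(z_p,z_{p+1})$ for each plane $\mathcal P_p$. Here $W$ is (2.4) for $\psi_1/\psi_0$. Such a factor does not vanish in a band or at a double root. In a gap it vanishes exactly at bound states, and simply, because $f'(b)f'(c)<0$. Hence $d=|B|$.

*Step 4: the formula.* Write
$$G_S(z)=\chi_S(z)\prod_{(b,c)\in B}(z-c),\qquad\chi_S(z)=1+\sum_{\beta=(b,c)\in B}\frac{\eta_\beta(S)}{z-c}.$$
The wave functions at $b$ and $c$ are real, nonzero and proportional. This gives the linear system
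$$\eta_\beta(S)=-(b-c)\phi_\beta(S)\chi_S(b),\qquad\phi_\beta(S)=A_\beta\frac{e(S;b)}{e(S;c)},\tag{6.2}$$
with real constants $A_\beta\ne0$.

As $x\to+\infty$, all $\phi_\beta$ tend to $0$. So $G_S$ has a zero at $c+(b-c)\phi_\beta(S)(1+o(1))$. Let $S'$ lie above $S$ across a wire of weight $\alpha$. The residue of the ratio $(z-\alpha)G_{S'}/G_S$ at this zero is
$$-(b-c)^2\phi_\beta(S)(1+o(1)).$$
The ratio preserves $\mathbb H$, so the residue is negative and $A_\beta>0$. Define $X_\beta$ by $A_\beta=\exp(\gamma_\beta X_\beta)$.

By Cauchy's determinant formula, as in [GP, §6.3], the determinant of (6.2) is $\tau_S>0$. Use the formula for a rank-one change of a determinant, together with
$$\frac1{b-c'}-\frac1{z-c'}=\frac{z-b}{(b-c')(z-c')}.$$
It shows that $\tau_S\chi_S(z)$ is obtained from $\tau_S$ by multiplying each $\phi_\beta$ by $(z-b)/(z-c)$. In particular $\chi_S(\alpha)=\tau_{S'}/\tau_S$.

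At a crossing with descending weight $\alpha$ and ascending weight $\alpha'$, equation (4.1) reads
$$(z-\alpha')\chi_{\mathsf l}-(z-\alpha)\chi_{\mathsf r}=a\chi_{\mathsf b}.\tag{6.3}$$
Setting $z=\alpha$ gives (1.1).

*Step 5: the energy.* Evaluating (6.3) at $z=\infty$, $\alpha$ and $\alpha'$ gives
$$a-w=\sum_\beta\big(\eta_\beta(\mathsf l)-\eta_\beta(\mathsf r)\big),\qquad w\log\frac aw=\alpha\log\frac{\chi_{\mathsf l}(\alpha)}{\chi_{\mathsf b}(\alpha)}+\alpha'\log\frac{\chi_{\mathsf b}(\alpha')}{\chi_{\mathsf r}(\alpha')}.$$
The first expression telescopes along the $n$ levels, and the second along the $n$ wires. We have $\chi\to1$ at $+\infty$ and $\chi\to\prod_B(z-b)/(z-c)$ at $-\infty$. Therefore
$$H(y)=\sum_B\Big(-n(b-c)-\sum_{j=1}^n\alpha_j\log\frac{b-\alpha_j}{c-\alpha_j}\Big)=-\sum_B\int_c^b\frac{zf'(z)}{f(z)}\,dz=\sum_BH_\beta.\qquad∎$$

## 7. Proof of Theorem 1

The finiteness assertions were proved in §5. Fix $B$ as in part 2, and let $t_j\to\infty$ be arbitrary.

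Pass to a subsequence along which each difference $x_\beta(t_j)-x_{\beta'}(t_j)$, for $\beta,\beta'\in B$, is constant or tends to $\pm\infty$. This divides $B$ into clusters $B_1,\dots,B_r$, ordered from left to right. Let $x_j^i$ be the centre of one member of $B_i$. By Propositions 5.1 and 6.1, along a further subsequence
$$y^{t_j}_{x_j^i+\,\cdot}\longrightarrow Q_{B_i}(X^i).$$
No bound state outside $B$ occurs here, because it would have a different speed. The clusters separate, so Fatou's lemma gives $\sum_BH_\beta\le H(y^0)$. Exhausting $\mathcal B$ proves part 1.

Translating a multisoliton shifts all its positions $X_\beta$ equally. The formula for $\tau$ shows what happens when positions diverge. If $X_{\beta'}\to-\infty$, that soliton drops out. If $X_{\beta'}\to+\infty$, it drops out and multiplies each remaining $\phi_\beta$ by $K_{\beta\beta'}$, because the overall factor $\phi_{\beta'}$ cancels in (1.1). Accordingly, for $\beta\in B_i$ set
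$$X_\beta^{(j)}=x_j^i+X_\beta^i-\frac1{\gamma_\beta}\sum_{\beta'\in B_{i+1}\cup\dots\cup B_r}\log K_{\beta\beta'}.$$

Take any integers $x_j$, and pass to a subsequence along which the translates converge. If $x_j-x_j^i$ is bounded for some $i$, then $y^{t_j}_{x_j}-Q_B(X^{(j)})_{x_j}\to0$.

Otherwise $Q_B(X^{(j)})_{x_j}\to y^{\rm vac}$. In this case the limit of $y^{t_j}_{x_j+\,\cdot}$ is a multisoliton with parameters in $\mathcal B\setminus B$, so its energy is at most $\sum_{\mathcal B\setminus B}H_\beta$. On bounded sets of states, $|y-y^{\rm vac}|\le C\,\mathfrak h(y)^{1/2}$. Hence
$$\limsup_j\ \sup_x\big|y_x^{t_j}-Q_B(X^{(j)})_x\big|\le C\Big(\sum_{\mathcal B\setminus B}H_\beta\Big)^{1/2}.\tag{7.1}$$

Finally, choose $X(t)$ to minimize $\sup_x|y_x^t-Q_B(X)_x|$, up to $1/t$, subject to $|X_\beta-x_\beta(t)|\le\sqrt t$. Then $X_\beta(t)=\sigma_\beta t+o(t)$. The positions $X^{(j)}$ satisfy this constraint for large $j$. So every sequence of times tending to infinity has a subsequence along which $X(t)$ satisfies the bound (7.1). This proves part 2. ∎

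## References

[BDV] C. Bonatti, L. Díaz, M. Viana, *Dynamics Beyond Uniform Hyperbolicity*, Springer, 2005.

[BG] J. Bochi, N. Gourmelon, Some characterizations of domination, *Math. Z.* 263 (2009); arXiv:0808.3811.

[CL] C. Charlier, J. Lenells, The soliton resolution conjecture for the Boussinesq equation, arXiv:2303.10485.

[De] S. Denisov, On a conjecture by Y. Last, *J. Approx. Theory* 158 (2009).

[DK] P. Deift, R. Killip, On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials, *Comm. Math. Phys.* 203 (1999).

[DVZ] P. Deift, S. Venakides, X. Zhou, The collisionless shock region for the long-time behavior of solutions of the KdV equation, *Comm. Pure Appl. Math.* 47 (1994).

[ES] W. Eckhaus, P. Schuur, The emergence of solitons of the Korteweg–de Vries equation from arbitrary initial conditions, *Math. Methods Appl. Sci.* 5 (1983).

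[GGM] L. Gassot, P. Gérard, P. D. Miller, A proof of the soliton resolution conjecture for the Benjamin–Ono equation, arXiv:2601.10488.

[GIP] M. Glick, R. Inoue, P. Pylyavskyy, Soliton cellular automata associated with infinite reduced words, arXiv:1712.08989.

[GP] M. Glick, P. Pylyavskyy, Discrete solitons in infinite reduced words, arXiv:1606.01213.

[GT] K. Grunert, G. Teschl, Long-time asymptotics for the Korteweg–de Vries equation via nonlinear steepest descent, *Math. Phys. Anal. Geom.* 12 (2009).

[HT] Z.-K. Huang, S.-F. Tian, On the Cauchy problem for the Sawada–Kotera equation, arXiv:2610.03097.

[Ki] R. Killip, Perturbations of one-dimensional Schrödinger operators preserving the absolutely continuous spectrum, *Int. Math. Res. Not.* (2002).

[Ko] S. Kotani, On limit set of KdV flow: an extension of Remling theorem, arXiv:1304.6785.

[KPV] C. Kenig, G. Ponce, L. Vega, Well-posedness and scattering results for the generalized Korteweg–de Vries equation via the contraction principle, *Comm. Pure Appl. Math.* 46 (1993).

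[MMT] Y. Martel, F. Merle, T.-P. Tsai, Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations, *Comm. Math. Phys.* 231 (2002).

[MS] J. Mallet-Paret, H. Smith, The Poincaré–Bendixson theorem for monotone cyclic feedback systems, *J. Dynam. Differential Equations* 2 (1990).

[PT] H.-Y. Pan, S.-F. Tian, Soliton resolution conjecture and soliton gases for the Benjamin–Ono equation with infinite-order multisolitons in the sharp well-posedness space, arXiv:2610.38198.

[R1] C. Remling, The absolutely continuous spectrum of Jacobi matrices, *Ann. of Math.* 174 (2011).

[R2] C. Remling, Generalized reflection coefficients, *Comm. Math. Phys.* 337 (2015).

[Ry] A. Rybkin, On the inverse scattering transform for the KdV equation with summable initial data, arXiv:2604.14412.
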